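# Subconvexity for GL(n) in the twist and principal level aspects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a power-saving subconvex bound for the twists of a cuspidal automorphic representation of $\mathrm{GL}_n/\mathbb Q$ by Dirichlet characters, for every $n$ and every modulus, including primes. More generally, if $\pi$ has a vector fixed by the principal congruence subgroup of level $q$, and its archimedean parameters are at most $T$, then $L(1/2,\pi)\ll T^{n/4+\varepsilon}q^{n/4-1/(14n^3)}$. No Ramanujan hypothesis is needed.

## 1. Introduction

Let $n\ge2$, and let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$ with unitary central character. Write $\mathfrak f$ for its conductor, $\prod_j\Gamma_{\mathbb R}(s+\mu_j)$ for its gamma factor, and $C(\pi)=\mathfrak f\prod_j(1+|\mu_j|)$. The subconvexity problem asks for a power saving over the convexity bound $L(1/2,\pi)\ll C(\pi)^{1/4+\varepsilon}$. A basic case is the twist problem: for fixed $\pi$ and Dirichlet characters $\chi$ of conductor $q$, show that
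$$L(1/2,\pi\otimes\chi)\ll_\pi q^{n/4-\delta}\quad\text{for some }\delta>0.\tag{1.1}$$

### Previous results

Soundararajan [S] saved $(\log C(\pi))^{1-\varepsilon}$ under a weak Ramanujan hypothesis. Soundararajan and Thorner [ST] proved unconditionally that
$$L(1/2,\pi)\ll_n C(\pi)^{1/4}(\log C(\pi))^{-1/(10^{17}n^3)}.\tag{1.2}$$

The bound (1.1) is due to Burgess [Bu] in degree 1, and to Duke–Friedlander–Iwaniec [DFI] and Michel–Venkatesh [MV] in degree 2. In degree 3 the principal cases are due to Blomer [Bl] and Munshi [Mu]; see also [HoN, Lin, Ber].

In arbitrary degree, Nelson [N1] solved the $t$-aspect problem. Marshall [Ma] and Hu–Nelson [HN1] treated non-archimedean aspects for unitary groups. Hu–Nelson [HN2] then treated standard $L$-functions in the level aspect under a local uniform growth condition. The local theory of [HN1] needs even depth, which for twists means square conductor. In [HN1, §1.2], prime conductor with $n\ge4$ is called the "remaining essential case" of (1.1). To my knowledge, the logarithmic savings of [S, ST] were the best known there for general $\pi$.

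### New results

Let $K(q)$ be the kernel of $\mathrm{GL}_n(\widehat{\mathbb Z})\to\mathrm{GL}_n(\mathbb Z/q)$.

**Theorem 1.** *Suppose that $\pi$ has a nonzero $K(q)$-fixed vector, and that $|\mu_j|\le T$ for all $j$, where $T\ge1$. Then*
$$L(1/2,\pi)\ll_{n,\varepsilon}T^{\frac n4+\varepsilon}\,q^{\frac n4-\frac1{14n^3}}.$$

We always have $\mathfrak f\le q^n$. Theorem 1 is subconvex in the level aspect when $\mathfrak f$ is close to $q^n$, whatever the factorization of $q$ and the type of the local components. It does not address families in which the conductor drops substantially, such as prime $\mathfrak f$.

**Corollary 2.** *For fixed $\pi$, every primitive Dirichlet character $\chi$ of conductor $q$, and every real $t$,*
$$L(\tfrac12+it,\pi\otimes\chi)\ll_{\pi,\varepsilon}(1+|t|)^{\frac n4+\varepsilon}q^{\frac n4-\frac1{14n^3}}\tag{1.3}$$
*and*
$$L(\tfrac12+it,\pi\otimes\chi)\ll_\pi\big(q(1+|t|)\big)^{\frac n4-\frac1{25n^8}}.\tag{1.4}$$

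This solves the twist problem over $\mathbb Q$ in every degree, jointly in $q$ and $t$. By [NT], it applies for example to all symmetric powers of a non-CM holomorphic newform of weight at least 2.

*Proof of Corollary 2.* If $\pi$ has a $K(q_0)$-fixed vector, then $\pi\otimes\chi|\cdot|^{it}$ has a $K(q_0q)$-fixed vector. This gives (1.3), and also (1.4) for bounded $t$.

Nelson [N1, Theorem 1.2(b)] proved that $L(1/2,\pi)\ll\mathfrak f^{1/2}T^{n/4-1/(6n^4)}$ whenever all $|\mu_j|\asymp T$. For large $|t|$, apply this to the twist. Multiply its $\kappa$-th power by the $(1-\kappa)$-th power of (1.3), with $\kappa=1/(4n^4)$. The saving over $(q|t|)^{n/4}$ is at least $q^{1/(128n^3)}|t|^{1/(24n^8)-\varepsilon}$, which gives (1.4). ∎

Nelson's theorem is used only for (1.4).

### Method

We take from [N1] the strategy of amplifying the period of a cusp form against a wave packet of Eisenstein series on $\mathrm{GL}_{n-1}$. We work with vector-valued forms. After amplification, everything depends on the norm of a sum of orthogonal projections $P_e$, indexed by rational idempotent matrices $e$ of rank one. There are three new steps.

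1. The $P_e$ satisfy a Bessel inequality along certain "lines" of idempotents (§2). This follows from Schur's lemma and the Godement–Jacquet functional equation.
2. The Bessel inequality forces pairwise almost orthogonality, for every modulus (§3). As in [N2], we exploit the centre of $\mathrm{GL}_{n-1}$. No estimate for character sums is needed.
3. The Bessel inequality also controls the cusp, in combination with a Rankin–Selberg bound for the cusp form (§§4–5). We therefore need only the global $L^2$-norm of the wave packet, in place of the local growth estimates of [N1].

### Notation

Put $m=n-1$ and $\nu=mn/2$. Let $G=\mathrm{GL}_n$, with centre $Z$. Let $H=\mathrm{GL}_m$ sit in the upper left corner, and put $M=HZ$. Let $N$ be the upper unipotent group, $N_H=N\cap H$, and $U\subset N$ the last-column subgroup. Let $B$ be the **lower** triangular subgroup of $H$.

The group $Q=HU$ is the stabilizer of the row vector $y_0=(0,\dots,0,1)$, and $M$ is the centralizer of $e_0=\mathrm{diag}(0,\dots,0,1)$. An additive character extends to $N$ by $\psi(u)=\psi(\sum u_{i,i+1})$.

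Measures at finite places give volume one to integral points. Implied constants depend only on $n$ and on $\varepsilon>0$, which is arbitrarily small and may change from line to line.

## 2. A local Bessel inequality

In this section $q=p^k$ with $k\ge1$. Put $\mathfrak o=\mathbb Z_p$, $R=\mathfrak o/q$, $K=K(1)=G(\mathfrak o)$ and $K_H=H(\mathfrak o)$. Let $\psi$ be a character of $\mathbb Q_p$ with kernel $q\mathfrak o$.

Let $\pi$ be an irreducible unitary generic representation of $G(\mathbb Q_p)$ with $\pi^{K(q)}\ne0$, realized in its $\psi$-Whittaker model. Restriction to $H$ is injective, and $\|W\|^2=\int_{N_H\backslash H}|W|^2$ is $G$-invariant [Be]. Write the conductor of $\pi$ as $q^np^{-r}$.

Let $\mathcal H_0$ consist of those $W\in\pi^{K(q)}$ whose restriction to $H$ is supported in $N_HK_H$. Put
$$d_0=|N_H(R)\backslash H(R)|=q^\nu\prod_{i\le m}(1-p^{-i}).$$
For $j\le m$, let $U_j$ be the group of matrices $\left(\begin{smallmatrix}1_j&X\\0&1_{n-j}\end{smallmatrix}\right)$ with $X$ having entries in $(q/p)\mathfrak o$.

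If $W\in\pi^{K(q)}$ is nonzero at a diagonal matrix $a$, then $|a_1|\le\dots\le|a_n|$. If moreover $|a_j|<|a_{j+1}|$, then evaluation at $a$ is $U_j$-invariant. The Iwasawa decomposition of $H$ therefore gives:

> **(2.1)** If $W\in\pi^{K(q)}$ and $W\notin\mathcal H_0$, then for some $\kappa\in K_H$ and $j\le m$, the average of $\pi(\kappa)W$ over $U_j$ is nonzero.

For $1\le l\le k/2$, the group $K(q/p^l)/K(q)$ is abelian. Its characters are $\chi_\tau(g)=\psi(\operatorname{tr}\tau(g-1))$, with $\tau\in\mathrm{Mat}_n(\mathbb Z/p^l)$.

**Lemma 2.1.** *The space $\mathcal H_0$ is an irreducible $Q(R)$-module of dimension $d_0$. Its $K$-span $\mathcal H$ has dimension at most $(1-1/p)^{-n}q^\nu$.*

*Proof.* We follow the usual construction of Howe vectors. Choose $W\in\pi^{K(q)}$ and a diagonal $a$ with $W(a)\ne0$. Since $|a_1|\le\dots\le|a_n|$, the vector $\pi(a)W$ is fixed by the lower triangular part of $K(q)$. Its average over $K(q)$ thus equals its average over $N\cap K(q)$, which takes the value $W(a)$ at $1$. Averaging against $\bar\psi$ over $N(\mathfrak o)$ gives an $(N(\mathfrak o),\psi)$-eigenvector $W_0\in\pi^{K(q)}$ with $W_0(1)\ne0$.

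Suppose such an eigenvector is nonzero at $h\in\mathrm{GL}_j$, where $j\le m$. Equivariance under the $(j+1)$-st column of $N(\mathfrak o)$ shows that the last row of $h$ is $(0,\dots,0,1)$ modulo $q$. Hence $h\in N_H\,\mathrm{GL}_{j-1}\,(H\cap K(q))$. By descending induction on $j$, the restriction of the eigenvector to $H$ is supported on $N_H(H\cap K(q))$.

So $W_0$ is unique up to scalars. Its $K_H$-translates span $\mathcal H_0$, which has dimension $d_0$. This space is $Q(R)$-stable, because $U$ acts on restrictions to $H$ by multiplication. Uniqueness of the generator $W_0$ implies that $\mathcal H_0$ is irreducible under $Q(R)$, and that $\mathcal H$ is irreducible under $G(R)$.

If $k=1$, then $\mathcal H$ occurs in a representation parabolically induced from a cuspidal one. Cuspidal representations of $\mathrm{GL}_j(\mathbb F_p)$ have dimension $\prod_{i<j}(p^i-1)$ [Gr]. Hence $\dim\mathcal H$ is at most the number of complete flags in $\mathbb F_p^n$, which suffices.

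If $k\ge2$, take $l=1$. The $\tau$ occurring in $\mathcal H$ form one conjugacy class and have equal multiplicities. Those occurring in $W_0$ have ones on the subdiagonal and zeros below it, so they have a cyclic vector. The proportion of the class for which $y_0$ is cyclic is therefore at least $p^{-n}|\mathbb F_p[\tau]^\times|\ge(1-1/p)^n$.

For such $\tau$, the $\chi_\tau$-eigenspace lies in $\mathcal H_0$. Otherwise (2.1) would make $\kappa\tau\kappa^{-1}$ block upper triangular for some $\kappa\in K_H$, and $y_0$ would not be cyclic. Thus $(1-1/p)^n\dim\mathcal H\le d_0$. ∎

**Lemma 2.2.**

(a) *We have $r\ge0$.*

(b) *If $\chi_\tau$ occurs in $\pi^{K(q)}$, then the cokernel of $\tau$ on $(\mathbb Z/p^l)^n$ has at most $p^r$ elements.*

(c) *Let $\mathfrak l_i$ be the lattice of integral matrices with $i$-th row divisible by $q/p$ and all other rows divisible by $q$. If $r=0$, then no nonzero vector is fixed by the group $J_i=K\cap(1+\mathfrak l_i)$.*

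*Proof.* Let $\Phi$ be a Schwartz function supported in $\mathrm{Mat}_n(\mathfrak o)$ with $\int_K\Phi(g)\pi(g)\,dg\ne0$. Let $\widehat\Phi$ be its Fourier transform with respect to $\psi(\operatorname{tr}xy)$. We claim that the support of $\widehat\Phi$ contains a matrix $y$ with $\operatorname{ord}_p\det y\le r$.

Choose a matrix coefficient $f$ with $\int_K\Phi f\ne0$, and put $\check f(g)=f(g^{-1})$. Let $\mathcal Z(s,\Phi,f)=\int_G\Phi f\,|\det|^{s+m/2}$. The functional equation [GJ, Theorem 3.3] is an identity of Laurent polynomials in $X=p^s$:
$$\frac{\mathcal Z(1-s,\widehat\Phi,\check f)}{L(1-s,\widetilde\pi)}=c\,X^r\,\frac{\mathcal Z(s,\Phi,f)}{L(s,\pi)},\qquad c\ne0.$$
The exponent is $r$ because $\psi$ has kernel $q\mathfrak o$. The quotient on the right is a polynomial in $X^{-1}$ with nonzero constant term, so $X^r$ occurs on the right. Every exponent on the left is at least the minimum of $\operatorname{ord}_p\det$ on the support of $\widehat\Phi$. This proves the claim.

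Now take $\Phi$ to be $1_{K(q)}$, $\bar\chi_\tau1_{K(q/p^l)}$ and $1_{1+\mathfrak l_i}$ in turn. The transforms are supported, respectively, on integral matrices, on integral lifts of $\tau$, and on integral matrices with $i$-th column divisible by $p$. This gives (a), (b) and (c). ∎

**Proposition 2.3.** *Let $v\in\pi^{K(q)}$ be fixed by $B(\mathfrak o)$, and let $P$ be the orthogonal projection onto its $K_H$-span. Then*
$$\Big\|\sum_{u\in U(R)}\pi(u)P\pi(u)^{-1}\Big\|\le(1-1/p)^{-m}p^{3\nu r}.$$
*The same holds with $U$ replaced by its transpose.*

*Proof.* The second assertion follows from the first, applied to $g\mapsto\pi({}^tg^{-1})$. Indeed, this representation is $\widetilde\pi$, which has the same conductor, and $B$ is conjugate to its transpose under $K_H$.

The operator in question is positive and commutes with $Q(R)$. Its trace is at most
$$q^m|H(R)/B(R)|=(1-1/p)^{-m}d_0.$$
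Its top eigenspace contains an irreducible $Q(R)$-module $X$ lying in the $Q(R)$-span of $v$. It suffices to prove that $\dim X\ge d_0p^{-3\nu r}$. The projection $W$ of $v$ to $X$ is nonzero and $B(\mathfrak o)$-fixed.

*Case $r=0$.* We show that $W\in\mathcal H_0$, so that $X=\mathcal H_0$. If not, take $\kappa$ and $j$ from (2.1). We may multiply $\kappa$ by $N_H(\mathfrak o)$ on the left and by $B(\mathfrak o)$ on the right. By the Bruhat decomposition, we may thus assume that $\kappa$ is congruent modulo $p$ to a permutation matrix $w$.

Modulo $K(q)$, the group $K(p)$ centralizes $K(q/p)$; this is also true when $k=1$. Hence $\pi(\kappa)W$ is fixed by $wBw^{-1}\cap K(q/p)$. For some $i\le j$, the Borel subgroup $wBw^{-1}\cap\mathrm{GL}_j$ contains every element of $\mathrm{GL}_j$ that differs from the identity only in row $i$. Such elements of $K(q/p)$ normalize $U_j$. Together with $U_j$ and $K(q)$, they generate a group containing $J_i$. So the nonzero $U_j$-average of $\pi(\kappa)W$ is $J_i$-fixed, contradicting Lemma 2.2(c).

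*Case $r\ge1$.* If $k=1$, then $d_0\le p^\nu$ and there is nothing to prove. Otherwise put $l=\lfloor k/2\rfloor$, and choose $\chi_\tau$ occurring in $W$. Since $W$ is $B(\mathfrak o)$-fixed, the upper left $m\times m$ block $\tau_H$ of $\tau$ is strictly triangular. So $\tau_H^m=0$.

The restriction of $\chi_\tau$ to $Q\cap K(q/p^l)$ occurs in $X$, as do all its conjugates under $Q(\mathbb Z/p^l)$. We bound its stabilizer. If $g$ stabilizes it, then $g\tau g^{-1}=\tau+\xi y_0$ for some column $\xi$. From
$$\det(1-t\tau-t\xi y_0)=\det(1-t\tau)\big(1-t\,y_0(1-t\tau)^{-1}\xi\big)$$
we obtain $y_0\tau^i\xi=0$ for all $i\ge0$. Since $y_0g=y_0$, it follows that
$$y_0\tau^ig^{-1}=y_0(\tau+\xi y_0)^i=y_0\tau^i.$$
Thus $g-1$ factors through the quotient $C$ of $(\mathbb Z/p^l)^n$ by the span of the rows $y_0\tau^i$.

On $C$ the matrix $\tau$ acts through $\tau_H$, so $\tau^m$ kills $C$. Lemma 2.2(b) gives $|C|\le p^{rm}$. The stabilizer therefore has at most $|C|^n\le p^{2\nu r}$ elements. Finally,
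$$|Q(\mathbb Z/p^l)|=p^{2\nu l}\prod_{i\le m}(1-p^{-i})\ge d_0p^{-\nu}.$$
Hence $\dim X\ge d_0p^{-\nu-2\nu r}\ge d_0p^{-3\nu r}$. ∎

## 3. Almost orthogonality

From now on $\pi$, $q$ and $T$ are as in Theorem 1. Let $S$ consist of $\infty$ and the primes dividing $q$. Realize each $\pi_p$ in its Whittaker model for the standard character $\psi$ of $\mathbb A/\mathbb Q$. For $p\in S$ use the norm of $L^2(N_H\backslash H)$, which is invariant at infinity too [Ba].

Put $c_p=1/q$ for $p\mid q$, and $c_\infty=T$. Define
$$t_p=\mathrm{diag}(c_p^m,\dots,c_p,1),\qquad\psi_p^\flat(x)=\psi_p(c_px),\qquad W^\flat(g)=\delta_B(t_p)^{1/2}W(t_pg),$$
where $\delta_B(a)=\prod_{i<j\le m}|a_j/a_i|$. Then $W\mapsto W^\flat$ is an isometry onto the $\psi_p^\flat$-model.

For $p\mid q$ put $\Phi_p=1_{B(\mathbb Z_p)}$. Fix once and for all a nonzero, nonnegative $\Phi_\infty\in C_c^\infty(B(\mathbb R))$ that is right invariant under the diagonal sign matrices. For $p\in S$, let $W_p$ be the vector such that $W_p^\flat|_H$ is supported in $N_HB$ and
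$$W_p^\flat(ub)=\psi_p^\flat(u)\Phi_p(b).\tag{3.1}$$
For $p\mid q$, this vector exists by Lemma 2.1, lies in $\mathcal H_0$, and is $B(\mathbb Z_p)$-fixed. At infinity it exists because the Kirillov model contains $C_c^\infty(N_H\backslash H,\psi^\flat)$ [J].

Let $\mathcal H$ be the tensor product over $p\mid q$ of the spaces $\mathcal H$ of Lemma 2.1. It carries a unitary representation $\rho$ of $G(R)$, where now $R=\mathbb Z/q$, and
$$\dim\mathcal H\ll q^{\nu+\varepsilon}.\tag{3.2}$$
Let $V\subset\mathcal H$ be the $H(R)$-span of $\bigotimes_{p\mid q}W_p$. It is $M(R)$-stable.

Let $\mathcal X$ be the set of matrices $xy$ over $R$, where $x$ is a column, $y$ is a row and $yx=1$. These are the conjugates of $e_0$. For $e=ge_0g^{-1}$, put $V_e=\rho(g)V$, and let $P_e$ be the orthogonal projection onto $V_e$.

A *line* is a subset of $\mathcal X$ obtained by fixing $x$ or by fixing $y$. The two lines through $e_0$ are its orbits under $U(R)$ and ${}^tU(R)$. Proposition 2.3 therefore gives, for every line $\mathcal L$,
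$$\Big\|\sum_{e\in\mathcal L}P_e\Big\|\le\mathcal B:=\Big(\frac q{\varphi(q)}\Big)^m\Big(\frac{q^n}{\mathfrak f}\Big)^{3\nu}.\tag{3.3}$$

**Proposition 3.1.** *Let $e,e'\in\mathcal X$. Then $\|P_{e'}P_e\|\ll q^\varepsilon(\mathcal B/q')^{1/4}$ in each of the following cases:*

(i) *$e$ and $e'$ lie on a line, and $q'$ is the additive order of $e-e'$ in $\mathrm{Mat}_n(R)$;*

(ii) *$q'$ is the additive order of $\Theta=\operatorname{tr}(ee')\,(1-e)e'(1-e)$.*

*Proof.* We may assume $e=e_0$. For $f\in\mathcal X$ and $z\in R^\times$, put $a_f(z)=1+(z-1)f$. The centre of $H(R)$ lies in $B(R)$, so it acts trivially on $V$. Hence $a_f(z)$ acts on $V_f$ by the central character $\omega(z)$ of $\rho$.

Let $v\in V$ be a unit vector. Then $\|P_fv\|$ is unchanged when $f$ is conjugated by any $a_e(z)$.

(i) These conjugates of $e'$ are $\varphi(q')$ distinct points on a line. By (3.3), $\|P_{e'}v\|^2\le\min(1,\mathcal B/\varphi(q'))$, which suffices.

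(ii) Put $e(z)=a_{e'}(z)\,e\,a_{e'}(z)^{-1}$, so that $\rho(a_{e'}(z))v\in V_{e(z)}$. Since $V_{e'}$ lies in the $\omega$-eigenspace of $a_{e'}(R^\times)$,
$$\|P_{e'}v\|^2\le\frac1{\varphi(q)}\sum_z\bar\omega(z)\langle\rho(a_{e'}(z))v,v\rangle\le\frac1{\varphi(q)}\sum_z\|P_{e(z)}v\|.\tag{3.4}$$

The row factor of $e(z)$ is $y_0a_{e'}(z^{-1})=((z^{-1}-1)y',*)$, where $y'\in R^m$ is independent of $z$. We may rescale this row by a unit. Conjugation by $a_e(R^\times)$ rescales its last coordinate by an arbitrary unit. Every element of $R$ is a unit times a divisor of $q$. So $e(z)$ has an $a_e(R^\times)$-conjugate $\tilde e(z)$ with row factor $(d_1y',d_2)$, where $d_1,d_2\mid q$. All the $\tilde e(z)$ thus lie on $O(q^\varepsilon)$ lines.

Next, $e'ee'=\operatorname{tr}(ee')e'$ gives
$$(1-e)\tilde e(z)(1-e)=(1-e)e(z)(1-e)=(2-z-z^{-1})\Theta.$$
So $\tilde e(z)=\tilde e(z')$ implies $(z-z')(zz'-1)\equiv0\pmod{q'}$.

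For each solution there is a factorization $q'=q_1q_2$ with $z\equiv z'\pmod{q_1}$ and $zz'\equiv1\pmod{q_2}$. Put $h=(q_1,q_2)$. Then $z^2\equiv1\pmod h$, so there are $O(q^\varepsilon q'/h)$ choices of $z$ modulo $q'$. Each leaves at most $h$ choices of $z'$. Hence there are $O(q^{2+\varepsilon}/q')$ solutions modulo $q$.

Group the terms of (3.4) by the value of $\tilde e(z)$, and apply Cauchy–Schwarz and (3.3). This gives $\|P_{e'}v\|^2\ll q^\varepsilon(\mathcal B/q')^{1/2}$. ∎

## 4. Summing over rational idempotents

Put $\Gamma=G(\mathbb Z)$ and $\mathbb X=\Gamma Z(\mathbb R)\backslash G(\mathbb R)$. For $|\det g|=1$, let $1/Y(g)$ be the least length of a nonzero vector in the row lattice $\mathbb Z^ng$ or in its dual $g^{-1}\mathbb Z^n$. This defines a function $Y\gg1$ on $\mathbb X$.

A rational idempotent of rank one has the form $e=xy/d$, where $x$ and $y$ are primitive integer vectors and $d=d(e)=yx>0$. If $(d,q)=1$, it reduces to an element of $\mathcal X$. For $D\ge1$, let $\mathcal E(g)$ be the set of such $e$ with
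$$d(e)\le D,\qquad(d(e),q)=1,\qquad\|g^{-1}eg-e_0\|_{\mathrm{HS}}\le\tfrac14.$$
Put $\Sigma(g)=\big\|\sum_{e\in\mathcal E(g)}P_e\big\|$. This is also a function on $\mathbb X$.

**Proposition 4.1.** *If $\mathcal B^3D^{4n+9}\le q$, then $\Sigma(g)\ll q^\varepsilon Y(g)^{n+\varepsilon}$.*

*Proof.* By reduction theory we may take $g=ag_0$, where $a$ is a positive diagonal matrix of determinant one and $g_0$ lies in a fixed compact set. Then
$$|yg|\asymp\max_i|y_i|a_i,\qquad|g^{-1}x|\asymp\max_i|x_i|/a_i,\qquad Y\asymp\max(a_{\max},a_{\min}^{-1}).$$

We need two lattice point counts. First, the number of integer rows $y$ with $|yg|\le\sqrt{2D}$ is
$$\ll D^{n/2}\prod_i\max(1,a_i^{-1})=D^{n/2}\prod_i\max(a_i,a_i^{-1})^{1/2}\ll(DY)^{n/2}.\tag{4.1}$$
The same holds for columns $x$ with $|g^{-1}x|\le\sqrt{2D}$.

Second, let $\Pi(X)$ count the pairs of nonzero integer vectors with $|g^{-1}x||yg|\le X$. For every $X>0$,
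$$\Pi(X)\ll(X+X^n)\,Y^n\log(2+XY^2).\tag{4.2}$$
To prove this, pass to the weighted maximum norms above, which changes $X$ by a constant factor. Split dyadically according to the norm $\sigma$ of $y$, so that $a_{\min}\le\sigma\le Xa_{\max}$. Each range contributes
$$\ll\prod_i\max(1,\sigma/a_i)\max(1,Xa_i/\sigma).$$
This is log-convex in $\log\sigma$, so it is largest at an endpoint. At $\sigma=a_{\min}$ it equals $X^na_{\min}^{-n}$ if $X\ge1$. If $X<1$, each factor is at most $a_i/a_{\min}$ and the largest is $Xa_{\max}/a_{\min}$, so the product is at most $Xa_{\min}^{-n}$. The other endpoint is symmetric. This proves (4.2).

Every $e\in\mathcal E(g)$ satisfies $|g^{-1}x||yg|\le2D$.

*Case $Y\le\mathcal BD^2$.* Let $e\ne e'$ belong to $\mathcal E(g)$. Both $g^{-1}eg$ and $g^{-1}e'g$ are within $1/4$ of $e_0$, so $\operatorname{tr}(ee')\ge7/16$. The rational matrix $\Theta$ of Proposition 3.1 has entries $O(Y^2)$, and $d(e)^3d(e')^2\Theta$ is integral. If $\Theta\ne0$, its additive order modulo $q$ is therefore $\gg q/(D^5Y^2)$.

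If $\Theta=0$, then $(1-e)e'(1-e)=0$. So $e$ and $e'$ have the same image or the same kernel, and their reductions lie on a line. The additive order of $e-e'$ is then $\gg q/(D^2Y^2)$.

Schur's test, Proposition 3.1 and (4.2) now give
$$\Sigma(g)\le\max_e\sum_{e'}\|P_eP_{e'}\|\ll1+q^\varepsilon(DY)^n\Big(\frac{\mathcal BD^5Y^2}q\Big)^{1/4}\ll q^\varepsilon Y^n.$$

*Case $Y>\mathcal BD^2$.* For each $e$, one of $|g^{-1}x|$ and $|yg|$ is at most $\sqrt{2D}$. By symmetry it suffices to treat those $e$ with $|yg|\le\sqrt{2D}$.

Fix $y$ and $d$. The corresponding $e$ reduce to points of one line, and two of them have the same reduction only if their columns are congruent modulo $q$. So each point of the line occurs with multiplicity at most
$$1+\#\{x\ne0:|g^{-1}x||yg|\le4D/q\}.$$
Apply (3.3) and sum over $y$ and $d$. By (4.1) and (4.2),
$$\Sigma(g)\ll\mathcal BD\big((DY)^{n/2}+\Pi(4D/q)\big)\ll(\mathcal BD^2Y)^{n/2}+\frac{\mathcal BD^2}qY^{n+\varepsilon}\ll Y^{n+\varepsilon}.\qquad∎$$

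## 5. The size of the cusp forms

For a monomial $\mathsf X$ of length $i$ in the matrix units $E_{ab}\in\mathfrak{gl}_n(\mathbb R)$, put $\mathsf X_T=T^{-i}\mathsf X$. On the smooth vectors of $\pi_\infty$ define
$$\|W\|_j^2=\sum_{\operatorname{length}\mathsf X\le j}\|\mathsf X_TW\|^2.$$
These norms are $\mathrm O(n)$-invariant. A fixed compact subset of $G(\mathbb R)$ acts with operator norms $O_j(1)$.

The first part of the next lemma follows arguments of Kostant [Ko], Jacquet [J] and Nelson [N1]. The second is a relative trace estimate in the sense of Bernstein–Reznikov [BR].

**Lemma 5.1.**

(a) *For each $j$, we have $\|W_\infty\|_j\ll_j1$.*

(b) *Let $W$ run over a $\|\cdot\|_{3\nu}$-orthonormal basis of $\mathrm O(n)$-isotypic vectors. Then $\sum_W\|W\|_\nu^2\ll T^\nu$.*

*Proof.* (a) Give $E_{ab}$ degree $a-b+1$. A commutator has degree one less than the corresponding product. Let $z_1,\dots,z_n$ be the central elements of the enveloping algebra obtained by symmetrizing the coefficients of the characteristic polynomial. Then $z_j$ has degree $j$. It acts by a scalar $O(T^j)$, since the infinitesimal character is $O(T)$.

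Let $\mathcal J$ be the right ideal generated by the elements $E_{ab}-d\psi_\infty(E_{ab})$ with $a<b$. We claim that, modulo $\mathcal J$, every monomial $\mathsf X$ is a linear combination of products $z\mathsf X'$ with $\deg z+\deg\mathsf X'\le\deg\mathsf X$. Here $z$ is a monomial in the $z_j$, and $\mathsf X'$ is a monomial in the $E_{ab}$ with $a,b\le m$.

Indeed, by Poincaré–Birkhoff–Witt, the associated graded of the quotient by $\mathcal J$ is the polynomial ring in the $E_{ab}$ with $a\ge b$. These variables have positive degree. The symbol of $z_j$ is a coefficient of the characteristic polynomial of the matrix that has these entries, a nonzero constant on the superdiagonal, and zeros above it. It is therefore a nonzero multiple of $E_{n,n+1-j}$, plus a polynomial in the upper left block and in last-row entries of lower degree. So the $z_j$ and the upper left block generate the ring, and the claim follows by induction on the degree.

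Evaluation at $1$ kills $\mathcal J\pi_\infty$, and $\mathrm{Ad}(t_\infty)\mathsf X_T=T^{-\deg\mathsf X}\mathsf X$. Applying the claim to $\pi(t_\infty)W$ gives, for every smooth $W$,
$$|(\mathsf X_TW)^\flat(1)|\ll\sum_{\mathsf X'}|(\mathsf X_T'W)^\flat(1)|.$$
The sum is over a fixed finite set of monomials in $\mathrm{Lie}(H)$.

Apply this to $\pi(h)W_\infty$ and the monomials of $\mathrm{Ad}(h)\mathsf X$, for $h\in H(\mathbb R)$. By (3.1), $(\mathsf X_TW_\infty)^\flat|_H$ vanishes outside $N_H\operatorname{supp}\Phi_\infty$ and is $O(1)$ on $\operatorname{supp}\Phi_\infty$. This proves (a).

(b) If the Casimir operator of $\mathrm O(n)$ has eigenvalue $\kappa^2$ on $W$, with $\kappa\ge0$, then $\|W\|_\nu\ll(1+\kappa/T)^{-2\nu}\|W\|_{3\nu}$. By the subquotient theorem, the $\mathrm O(n)$-multiplicities in $\pi_\infty$ are at most those in $L^2(\mathrm O(n))$. Since $\dim\mathrm O(n)=\nu$, Weyl's law shows that $O(X^\nu)$ basis vectors have $\kappa\le X$, for $X\ge1$. Now sum dyadically. ∎

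Give $\mathcal V=\mathcal H\otimes\pi_\infty$ the tensor product norm, using $\|\cdot\|_{3\nu}$ on the second factor. For $v\in\mathcal V$, let $\phi_v$ be the cusp form whose Whittaker function is $v$ at $S$ and is spherical, with value $1$ at the identity, elsewhere.

Put $\mathcal N(g)=\sum_v|\phi_v(g)|^2$, summed over an orthonormal basis of pure tensors whose archimedean factors are as in Lemma 5.1(b). This sum is right $G(\widehat{\mathbb Z})$-invariant, so it is a function on $\mathbb X$. For every smooth $v$,
$$|\phi_v(g)|^2\le\mathcal N(g)\|v\|^2.\tag{5.1}$$

**Lemma 5.2.** $\displaystyle\int_{\mathbb X}\mathcal N(g)Y(g)^{n+\varepsilon}\,dg\ll(qT)^{\nu+O(\varepsilon)}$.

*Proof.* Let $s=1+\varepsilon$, and let $\mathsf E(g)=\sum_y|\det g|^s|yg|^{-ns}$, summed over primitive integer rows. Then $Y(g)^{ns}\le\mathsf E(g)+\mathsf E({}^tg^{-1})$. View $\mathsf E$ as an adelic Eisenstein series. For a $K(q)$-fixed pure tensor $v=\bigotimes_{p\in S}v_p$, Rankin–Selberg unfolding [JS] gives
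$$\int|\phi_v|^2\,\mathsf E=c_n\frac{L^S(s,\pi\times\widetilde\pi)}{\zeta^S(ns)}\prod_{p\in S}|c_p|_p^{\nu\varepsilon}\int_{K_p}\int_{N_H\backslash H}|v_p^\flat(hk)|^2|\det h|^\varepsilon\,dh\,dk.\tag{5.2}$$
Here $K_p$ is the standard maximal compact subgroup, and $c_n$ is a constant depending only on $n$.

The $L$-value is $O((qT)^\varepsilon)$ by [Li, Theorem 2]. For $p\mid q$, we have $|\det h|\le1$ on the support, so the local integral is at most $\|v_p\|^2$.

At infinity, take $\mathsf X=\prod_{i\le m}E_{i,i+1}^i$, which has length $\nu$. For every smooth $W$ and diagonal $a\in H(\mathbb R)$,
$$|(\mathsf X_TW)^\flat(a)|=(2\pi)^\nu|\det a|\,|W^\flat(a)|.$$
Since $|\det h|^\varepsilon\le1+|\det h|^2$, the local integral is $O(\|v_\infty\|_\nu^2)$. Thus
$$\int|\phi_v|^2\,\mathsf E\ll(qT)^{O(\varepsilon)}\|v_\infty\|_\nu^2\prod_{p\mid q}\|v_p\|^2.$$

Taking the residue of (5.2) at $s=1$ shows that the Petersson and Whittaker norms are proportional, with the same constant for $\pi$ and $\widetilde\pi$. The map $\phi(g)\mapsto\phi({}^tg^{-1})$ from $\pi$ to $\widetilde\pi$ therefore preserves all our norms. So the same bound holds with $\mathsf E({}^tg^{-1})$. Now sum over the basis, using (3.2) and Lemma 5.1(b). ∎

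## 6. The period

Put $[H]=H(\mathbb Q)\backslash H(\mathbb A)$ and $\mathbf K=\mathrm O(m)\times H(\widehat{\mathbb Z})$. The vector $v_0=\bigotimes_{p\in S}W_p$ is fixed by $B(\mathbb A)\cap\mathbf K$. By Lemma 5.1(a), $\|v_0\|\ll1$.

Choose an orthonormal basis $(f_i)_{i\ge1}$ of $L^2\big((B(\mathbb A)\cap\mathbf K)\backslash\mathbf K/(H\cap K(q))\big)$ consisting of $\mathrm O(m)$-isotypic pure tensors. Expand
$$\pi(k)^{-1}v_0=\sum_if_i(k)\,v_i\qquad(k\in\mathbf K).\tag{6.1}$$
Then $v_i\in V\otimes\pi_\infty$ and $\sum_i\|v_i\|^2=\|v_0\|^2\ll1$.

For $s\in\mathbb C^m$ put $b^s=\prod_j|b_{jj}|^{s_j}$ and $f_{i,s}(bk)=\delta_B(b)^{1/2}b^sf_i(k)$. Let $E_i(h,s)$ be the associated Eisenstein series on $H$. Define
$$Z_p(s)=t_p^s\int_{B(\mathbb Q_p)}\Phi_p(b)\delta_B(b)^{1/2}b^s\,db,\qquad\Lambda(s)=\frac{\prod_jL^S(\frac12+s_j,\pi)}{\prod_{j<j'}\zeta^S(1+s_{j'}-s_j)}\prod_{p\in S}Z_p(s),$$
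where $db$ is left Haar measure. For imaginary $s$, we have $|Z_p(s)|=1$ when $p\mid q$. Also $|Z_\infty(s)|\gg1$ for imaginary $s$ in a fixed neighbourhood of $0$.

Let $\mathcal C=\{s\in i\mathbb R^m:\operatorname{Im}s_1<\dots<\operatorname{Im}s_m\}$.

**Lemma 6.1.** *Locally uniformly for $s\in\mathcal C$,*
$$\sum_i\int_{[H]}\phi_{v_i}(h)E_i(h,s)\,dh=\Lambda(s).$$

*Proof.* Cusp forms on $G$ decay rapidly on $[H]$. Apply the $\mathrm{GL}_n\times\mathrm{GL}_{n-1}$ unfolding and unramified computation [JS], together with the Casselman–Shalika formula. Each integral equals the displayed ratio of $L$-functions times
$$\prod_{p\in S}\int_{N_H\backslash H}v_{i,p}(h)\Big(\int_{N_H}f_{i,s,p}(uh)\psi_p(u)\,du\Big)dh.$$
The inner Jacquet integrals continue to entire families of continuous functionals; at infinity, see [W, §15.4].

The restrictions $v_{i,p}|_H$ are supported in a common compact set modulo $N_H$. At finite places the sum over the basis is finite. At infinity the $v_{i,\infty}(h)$ are Fourier coefficients of the smooth function $k\mapsto W_\infty(hk^{-1})$, so they decay faster than any power of the $\mathrm O(m)$-type. The sum of the local integrals thus converges locally uniformly to an entire function of $s$.

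We evaluate it where the Jacquet integrals converge absolutely. By (6.1) and the Iwasawa decomposition, the factor at $p$ is
$$\int_H\sum_if_{i,s,p}(h)v_{i,p}(h)\,dh=\int_B\int_{\mathbf K_p}\delta_B(b)^{1/2}b^s\,\big(\pi(k)^{-1}W_p\big)(bk)\,dk\,db.$$
The last factor of the integrand is $W_p(b)$. Substituting $b\mapsto t_pb$ and using (3.1) gives $Z_p(s)$. ∎

Let $I$ be a finite set of indices comprising the whole basis at the finite places and finitely many basis vectors at infinity. For $\beta\in C_c^\infty(\mathcal C)$ put
$$\Psi_\beta(h)=\sum_{i\in I}\Big(\int_{\mathcal C}\beta(s)E_i(h,s)\,|ds|\Big)v_i\ \in V\otimes\pi_\infty.$$
By Langlands' Plancherel theorem [MW], the scalar wave packets here are orthogonal in $L^2([H])$. Each has norm a constant multiple of $\|\beta\|_2$, the constant depending only on $m$. So, uniformly in $I$,
$$\|\Psi_\beta\|_{L^2([H])}\ll\|\beta\|_2.\tag{6.2}$$

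For $k\in H(\widehat{\mathbb Z})$, (6.1) gives $\Psi_\beta(hk)=\rho(k)^{-1}\Psi_\beta(h)$. Hence on $H(\mathbb R)$ we have $\Psi_\beta(\gamma h)=\rho(\gamma)\Psi_\beta(h)$ for $\gamma\in\Gamma_H=H(\mathbb Z)$. Writing $\phi(g;v)=\phi_v(g)$, we get
$$\mathcal I:=\int_{[H]}\phi(h;\Psi_\beta(h))\,dh=\int_{\Gamma_H\backslash H(\mathbb R)}\phi(h;\Psi_\beta(h))\,dh.$$
By Lemma 6.1, $\mathcal I\to\int_{\mathcal C}\beta\Lambda$ as $I$ exhausts the basis.

Let $\Delta_a$ be the set of integer $n\times n$ matrices of determinant $\pm a$. The $E_i$ are Hecke eigenfunctions away from $q$. So for $(a,q)=1$ and $h\in H(\mathbb R)$,
$$\sum_{\gamma\in\Gamma_H\backslash(\Delta_a\cap H)}\rho(\gamma)^{-1}\Psi_\beta(\gamma h)=\Psi_{\beta'}(h),\qquad|\beta'|\le a^{(m-1)/2}\tau_m(a)|\beta|,\tag{6.3}$$
where $\tau_m$ is the $m$-fold divisor function.

## 7. Amplification and the proof of Theorem 1

Put $\eta=2/(27n^3)$, so that $\eta>1/(14n^3)$. It suffices to prove
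$$L(1/2,\pi)\ll(qT)^{n/4+\varepsilon}q^{-\eta}.\tag{7.1}$$
This follows from (1.2) if $q$ is bounded or if $\mathfrak f\le q^{n-4\eta}$. So assume that $q$ is large and $q^n/\mathfrak f\le q^{4\eta}$.

Put $A=q^{2m\eta}$ and $D=(2A)^n$. For integers $n\ge2$ we have $4mn(2n+9)\le40n^3/3$. Hence
$$\mathcal B^3D^{4n+9}\ll q^{4mn(2n+9)\eta+\varepsilon}\le q^{80/81+\varepsilon},$$
and Proposition 4.1 applies.

**Proposition 7.1.** $\displaystyle\int_{\mathcal C}|\Lambda(s)|^2\,|ds|\ll A^{-1}(qT)^{\nu+\varepsilon}$.

*Proof.* By duality, it suffices to prove $|\mathcal I|^2\ll A^{-1}(qT)^{\nu+\varepsilon}$ for $\|\beta\|_2=1$, uniformly in $I$.

*Step 1: thickening.* Let $\Omega$ be a small fixed neighbourhood of $1$ in the product set $U(\mathbb R)\,{}^tU(\mathbb R)$, such that $\|x^{-1}e_0x-e_0\|_{\mathrm{HS}}\le1/4$ for $x\in\Omega$. Multiplication identifies $M(\mathbb R)\times\Omega$ with an open subset of $G(\mathbb R)$, on which Haar measure is a product measure. Define
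$$F(zhx)=\pi_\infty(zx)^{-1}\Psi_\beta(h)\qquad(z\in Z(\mathbb R),\ h\in H(\mathbb R),\ x\in\Omega),$$
and put $F=0$ elsewhere. Then $F$ takes values in $V\otimes\pi_\infty$.

We have $F(\gamma g)=\rho(\gamma)F(g)$ for $\gamma\in\Gamma_M=M(\mathbb Z)=\{\pm1\}\Gamma_H$. For $\gamma=-1$, this holds because the global central character is trivial at $-1$. Since $\phi(zhx;F(zhx))=\phi(h;\Psi_\beta(h))$,
$$\mathcal I=c\int_{\Gamma_MZ(\mathbb R)\backslash G(\mathbb R)}\phi(g;F(g))\,dg$$
for a fixed $c>0$. Write $\|\cdot\|_2$ for the $L^2$-norm on this quotient. By (6.2), $\|F\|_2\ll1$.

For $(b,q)=1$, put
$$F_b(g)=\sum_{\mu\in\Gamma_M\backslash(\Delta_b\cap M)}\rho(\mu)^{-1}F(\mu g).$$
This is again supported in $M(\mathbb R)\Omega$, with values in $V\otimes\pi_\infty$. Each $\mu$ is the product of an integer matrix in $H$ and a matrix $\mathrm{diag}(1,\dots,1,b')$. The latter is central in $M$, so it acts isometrically. By (6.2) and (6.3),
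$$\|F_b\|_2\ll b^{(m-1)/2}\tau_n(b).\tag{7.2}$$

*Step 2: Hecke operators.* Let $\lambda(a)$ be the Dirichlet coefficients of $L(s,\pi)$. For $(a,q)=1$ and $g\in G(\mathbb R)$,
$$a^{m/2}\lambda(a)\,\phi(g;v)=\sum_{\gamma\in\Delta_a/\Gamma}\phi(\gamma^{-1}g;\rho(\gamma)^{-1}v).$$
Insert this in the integral for $\mathcal I$, substitute $g\mapsto\gamma g$, and fold:
$$a^{m/2}\lambda(a)\,\mathcal I=c\int_{\mathbb X}\sum_{\gamma\in\Gamma_M\backslash\Delta_a}\phi\big(g;\rho(\gamma)^{-1}F(\gamma g)\big)\,dg.\tag{7.3}$$
The rearrangement is absolutely convergent. Indeed, cusp forms decay rapidly on $[H]$, and $\Psi_\beta$ is square integrable with values in a finite-dimensional space.

Group the terms according to $e=\gamma^{-1}e_0\gamma=xy/d$. Let $\gamma_e$ have last row $y$, and let its first $m$ rows be a basis of the integer rows annihilating $x$. Then $|\det\gamma_e|=d$. The integer matrices $\gamma$ that give $e$ are exactly the $\mu\gamma_e$ with $\mu$ an integer matrix in $M(\mathbb Q)$. So $d\mid a$, and the vectors in (7.3) attached to $e$ add up to $\rho(\gamma_e)^{-1}F_{a/d}(\gamma_eg)$.

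*Step 3: the amplifier.* Let $\ell\nmid q$ be prime. The product of the Satake parameters at $\ell$ has modulus one. It is also a fixed polynomial, without constant term, in $\lambda(\ell),\dots,\lambda(\ell^n)$. Hence $|\lambda(\ell^j)|\gg1$ for some $1\le j\le n$.

Choose one such power for each prime $\ell\in[A,2A]$ not dividing $q$. Call the resulting set $\mathcal A$, so that $|\mathcal A|\gg A/\log A$. Put
$$G_d=\sum_{a\in\mathcal A,\ d\mid a}\frac{F_{a/d}}{a^{m/2}\lambda(a)},\qquad w_e(g)=\rho(\gamma_e)^{-1}G_{d(e)}(\gamma_eg)\in V_e\otimes\pi_\infty.$$
The vector $w_e(g)$ vanishes unless $e\in\mathcal E(g)$. So (7.3) gives
$$|\mathcal A|\,\mathcal I=c\int_{\mathbb X}\phi\Big(g;\sum_{e\in\mathcal E(g)}w_e(g)\Big)dg.\tag{7.4}$$

By (7.2), $\|G_1\|_2\ll\sum_{a\in\mathcal A}a^{-1/2}\ll A^{1/2}$. There are $O(A)$ other relevant values of $d$. Each divides exactly one $a\in\mathcal A$, and satisfies $\|G_d\|_2\ll d^{-m/2}$ and $|\Delta_d/\Gamma|\ll d^m$. The $\gamma_e$ with $d(e)=d$ are distinct in $\Gamma_M\backslash\Delta_d$. Unfolding therefore gives
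$$\int_{\mathbb X}\sum_e\|w_e(g)\|^2\,dg\le\sum_d|\Delta_d/\Gamma|\,\|G_d\|_2^2\ll A.\tag{7.5}$$

*Step 4: orthogonality.* Since $w_e=(P_e\otimes1)w_e$, we have
$$\Big\|\sum_ew_e(g)\Big\|^2\le\Sigma(g)\sum_e\|w_e(g)\|^2.$$
Apply (5.1) and Cauchy–Schwarz to (7.4). Then use (7.5), Proposition 4.1 and Lemma 5.2:
$$|\mathcal A|^2|\mathcal I|^2\ll A\int_{\mathbb X}\mathcal N(g)\Sigma(g)\,dg\ll A\,(qT)^{\nu+\varepsilon}.\qquad∎$$

*Proof of Theorem 1.* Fix a small closed interval $J$ about $0$ such that $|Z_\infty|\gg1$ on $(iJ)^m$. Put $f(t)=L(\frac12+it,\pi)$ and $\mathcal M=\max_J|f|$. We may assume $\mathcal M\ge1$.

Cauchy's formula and the polynomial growth of $L(s,\pi)$ give $\max_J|f^{(j)}|\ll_j(qT)^{O(1)}$, with an exponent independent of $j$. The Landau–Kolmogorov inequality on $J$ states that
$$\max_J|f'|\ll_j\mathcal M+\mathcal M^{1-1/j}\max_J|f^{(j)}|^{1/j}.$$
Taking $j$ large gives $\max_J|f'|\ll(qT)^\varepsilon\mathcal M$. Hence $|f|\ge\mathcal M/2$ on a subinterval $J'$ of length $\gg(qT)^{-\varepsilon}$.

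Restrict the integral in Proposition 7.1 to those $s\in(iJ')^m$ whose consecutive coordinates are at least $|J'|/(2m)$ apart. This set has measure $\gg(qT)^{-O(\varepsilon)}$. On it, the zeta values in the denominator of $\Lambda$ are $\ll(qT)^{O(\varepsilon)}$.

The local parameters of $\pi$ at every prime $p$ have modulus at most $p^{1/2-1/(n^2+1)}$, by Luo–Rudnick–Sarnak and Müller–Speh; see [ST, §2]. Hence $|L_p(\frac12+it,\pi)|\ll1$, and so $|L^S(\frac12+it,\pi)|\gg q^{-\varepsilon}|f(t)|$. We conclude that
$$\mathcal M^{2m}\ll A^{-1}(qT)^{\nu+\varepsilon}.$$
Since $A=q^{2m\eta}$ and $\nu/(2m)=n/4$, this gives (7.1). ∎

## References

- [Ba] E. M. Baruch, *A proof of Kirillov's conjecture*, Ann. of Math. 158 (2003).
- [Be] J. Bernstein, *P-invariant distributions on GL(N) and the classification of unitary representations of GL(N) (non-Archimedean case)*, Lecture Notes in Math. 1041 (1984).
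- [BR] J. Bernstein and A. Reznikov, *Sobolev norms of automorphic functionals*, IMRN (2002).
- [Ber] F. Berta, *Subconvexity problem on GL₃ over number fields: the twist aspect*, arXiv:2602.20095.
- [Bl] V. Blomer, *Subconvexity for twisted L-functions on GL(3)*, Amer. J. Math. 134 (2012).
- [Bu] D. A. Burgess, *On character sums and L-series II*, Proc. London Math. Soc. 13 (1963).
- [DFI] W. Duke, J. Friedlander and H. Iwaniec, *Bounds for automorphic L-functions*, Invent. Math. 112 (1993).
- [GJ] R. Godement and H. Jacquet, *Zeta functions of simple algebras*, Lecture Notes in Math. 260 (1972).
- [Gr] J. A. Green, *The characters of the finite general linear groups*, Trans. Amer. Math. Soc. 80 (1955).
- [HoN] R. Holowinsky and P. Nelson, *Subconvex bounds on GL₃ via degeneration to frequency zero*, Math. Ann. 372 (2018).
- [HN1] Y. Hu and P. Nelson, *Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects*, arXiv:2309.06314.
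- [HN2] Y. Hu and P. Nelson, *The subconvexity bound for standard L-function in level aspect*, arXiv:2503.12310.
- [J] H. Jacquet, *Distinction by the quasi-split unitary group*, Israel J. Math. 178 (2010).
- [JS] H. Jacquet and J. Shalika, *On Euler products and the classification of automorphic representations I, II*, Amer. J. Math. 103 (1981).
- [Ko] B. Kostant, *On Whittaker vectors and representation theory*, Invent. Math. 48 (1978).
- [Li] X. Li, *Upper bounds on L-functions at the edge of the critical strip*, IMRN (2010).
- [Lin] Y. Lin, *Bounds for twists of GL(3) L-functions*, J. Eur. Math. Soc. 23 (2021).
- [Ma] S. Marshall, *Subconvexity for L-functions on U(n)×U(n+1) in the depth aspect*, arXiv:2309.16667.
- [MV] P. Michel and A. Venkatesh, *The subconvexity problem for GL₂*, Publ. Math. IHÉS 111 (2010).
- [MW] C. Mœglin and J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge, 1995.
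- [Mu] R. Munshi, *The circle method and bounds for L-functions IV*, Ann. of Math. 182 (2015).
- [N1] P. Nelson, *Bounds for standard L-functions*, arXiv:2109.15230.
- [N2] P. Nelson, *Spectral aspect subconvex bounds for $U_{n+1}\times U_n$*, arXiv:2012.02187.
- [NT] J. Newton and J. Thorne, *Symmetric power functoriality for holomorphic modular forms II*, Publ. Math. IHÉS 134 (2021).
- [S] K. Soundararajan, *Weak subconvexity for central values of L-functions*, Ann. of Math. 172 (2010).
- [ST] K. Soundararajan and J. Thorner, *Weak subconvexity without a Ramanujan hypothesis*, with an appendix by F. Brumley, Duke Math. J. 168 (2019).
- [W] N. Wallach, *Real reductive groups II*, Academic Press, 1992.
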